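\documentclass[11pt,leqno]{article}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\sech}{\operatorname{sech}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vk}{\varkappa}
\newcommand{\cE}{{\cal E}}
\newcommand{\cM}{{\cal M}}
\newcommand{\cN}{{\cal N}}
\newcommand{\cP}{{\cal P}}
\newcommand{\cR}{{\cal R}}
\newcommand{\cV}{{\cal V}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\title{Asymptotic stability and soliton resolution for propagating phase boundaries in Korteweg's model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

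\begin{abstract}
Benzoni-Gavage, Danchin, Descombes and Jamet proved orbital stability of the heteroclinic phase boundaries of Korteweg's model, and of the homoclinic ones with convex moment of instability. Zumbrun showed that the convexity condition is sharp. Here we determine what becomes of the perturbed wave, for constant capillarity, general pressure and arbitrary amplitude. All of these waves are asymptotically stable in the energy space. If the endstates are genuinely nonlinear, the solution resolves, throughout the subsonic cone, into a phase boundary and two finite or infinite trains of solitons. We assume no spectral condition, spatial decay or integrability.
\end{abstract}

\section{Introduction}

We study the large-time behavior of solutions of Korteweg's model
\begin{equation}\label{K}
v_t-u_x=0,\qquad u_t+p(v)_x=-\kappa v_{xxx}
\end{equation}
near a nonconstant traveling wave $U=(v,u)=\bar U(x-st)$, $\bar U(\pm\infty)=U_\pm$. Here $v$ is the specific volume, $u$ the velocity, $\kappa>0$ a constant, and $p$ any smooth pressure law, for instance that of van der Waals. The endstates are saddle points of the profile equation, that is,
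\[
s^2<c_\pm^2:=-p'(v_\pm),
\]
where $c_\pm>0$ are the sound speeds. A \emph{heteroclinic} wave, $U_-\ne U_+$, separates two phases. A \emph{homoclinic} wave, or soliton, belongs to a family $\bar U^s$ with fixed endstate, and its moment of instability $m$ satisfies
\[
m''(s)=\frac{d}{ds}\int(\bar v^s-v_\pm)(\bar u^s-u_\pm)\,dx .
\]

Benzoni-Gavage et al.\ \cite{BDDJ}, following \cite{GSS,BS}, proved that heteroclinic waves, and homoclinic waves with $m''>0$, are orbitally stable in the energy space $X=H^1\times L^2$. Zumbrun \cite{Z} proved that the linearized operator has a positive eigenvalue when $m''<0$. These results decide whether a perturbed wave stays close to its orbit, but not what it does there. Two obstacles stand in the way of an answer. The essential spectrum is the whole imaginary axis, and an embedded eigenvalue could sustain oscillations. Moreover, each phase carries solitons of arbitrarily small energy, with speeds close to $\pm c_\pm$. An arbitrarily small perturbation can therefore contain any number of them, and their collisions are not expected to be elastic.

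For $W=(v,u)$ write $e(W)=v^2+v_x^2+u^2$.

\begin{defi}\label{decay}
A function $W(t,x)$ \emph{decays in the wedge} $[a,b]$ if, as $T\to\infty$,
\[
\sup_{aT\le x\le bT}\int_T^{T+1}\!\!\int_{x-1}^{x+1}e(W)\to0
\qquad\text{and}\qquad
\frac1T\int_0^T\!\!\int_{at}^{bt}e(W)\,dx\,dt\to0 .
\]
\end{defi}

For the remainders below, the first component is uniformly continuous. It therefore tends to zero uniformly in the wedge.

\begin{theo}\label{main}
Let $\bar U$ be heteroclinic, or homoclinic with $m''(s)\ne0$. There are $\delta,\beta>0$ such that every solution $U\in C([0,\infty);\bar U+X)$ of \eqref{K} with
\begin{equation}\label{close}
\sup_{t\ge0}\ \inf_{\xi}\|U(t,\xi+\cdot)-\bar U\|_X\le\delta
\end{equation}
has the following properties.

{\rm(i)} There are a speed $s^*$ near $s$ and a $C^1$ function $\xi$ with $\dot\xi\to s^*$ such that $U-\bar U^{s^*}(x-\xi(t))$ decays in the wedge $[s-\beta,s+\beta]$. In the heteroclinic case $s^*=s$ and $\bar U^{s^*}=\bar U$.

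{\rm(ii)} Suppose also that $p''(v_\pm)\ne0$. For each sign there is an empty, finite or infinite sequence of solitons $U_j^\pm$ with endstate $U_\pm$, speeds $s_j^\pm$ and centers $x_j^\pm(t)$, such that for all $-c_-<a<b<c_+$ the remainder
\[
U(t,x)-\bar U^{s^*}(x-\xi(t))-\sum_\pm\ \sum_{j:\ a\le s_j^\pm\le b}\big(U_j^\pm(x-x_j^\pm(t))-U_\pm\big)
\]
decays in the wedge $[a,b]$. Here $\dot x_j^\pm\to s_j^\pm$, the distance between any two centers tends to infinity, and $s_j^\pm\to\pm c_\pm$ if the sequence is infinite.
\end{theo}

\begin{cor}\label{stab}
If $\bar U$ is heteroclinic, or homoclinic with $m''(s)>0$, then all data sufficiently close to $\bar U$ in $X$ give global solutions to which Theorem \ref{main} applies.
\end{cor}

By \cite{Z}, the sign condition is sharp except for the borderline case $m''=0$. No spectral hypothesis is needed, because of the following fact.

\begin{theo}\label{spec}
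For every pressure law and every wave as above, the linearized operator has no nonzero purely imaginary eigenvalue in $X$.
\end{theo}

\begin{rem}[Earlier results]
System \eqref{K} is also known as the generalized good Boussinesq equation. For solitons and power nonlinearities, local asymptotic stability was proved by Maul\'en and Mu\~noz \cite{MaMu2} for a range of speeds. Bae, Cuccagna, Del Santo and Maeda \cite{BCDM} extended it to all stable speeds, and proved Theorem \ref{spec} for those nonlinearities. The standing kink of the cubic model is treated in \cite{MaMu1}, and decay of small solutions in \cite{MPP}. See \cite{BGS,CGP} for related results on Schr\"odinger equations.

These stability results describe the solution near the wave. Part (ii) reaches the sonic lines, and $\delta$ does not depend on $a$ or $b$. It is an analogue, for a system that is in general not integrable, of the theorem of Eckhaus and Schuur \cite{ES} on the emergence of solitons for the Korteweg--de Vries (KdV) equation. The KdV approximation of the Boussinesq equation \cite{HG,HJ} holds on a bounded time interval for each given solution, and does not yield such a statement.
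\end{rem}

\begin{rem}[Method]
Theorem \ref{spec} comes from an invariant cone for the eigenvalue ODE. Part (i) then follows from a virial inequality closed by a linear smoothing estimate, a scheme taken from \cite{BCDM}. We obtain the linear estimate by compactness.

For part (ii) we remove solitons one at a time, starting from the inside of the cone. At the largest scale on which momentum still advances toward the inside, the long-wave limit is a KdV solution of possibly infinite mass. We prove that it is reflectionless, in the spirit of Remling and Kotani \cite{R,Ko}, and use Marchenko's representation \cite{Ma} to show that a leading soliton forms. The matter behind this soliton can only accelerate it. If we choose the fastest possible one, it must therefore persist.

Monotonicity of localized momentum goes back to Martel and Merle \cite{MM}, and its combination with the linear theory of Pego and Weinstein \cite{PW} to Mizumachi \cite{Mi}. One a priori bound uses the test function method of \cite{MP}.
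\end{rem}

\section{Preliminaries}\label{prelim}

By scaling we take $\kappa=1$. We modify $p$ away from the range of $\bar v$ so that it is defined on $\RR$ with bounded derivatives. Along the profile, $\bar u+s\bar v$ and $\bar v''+p(\bar v)+s^2\bar v$ are constant. Hence
\[
M\bar v'=0,\qquad M:=-\partial_x^2-p'(\bar v)-s^2,
\]
and $|\bar v'|\asymp e^{-\nu_\pm|x|}$ at $\pm\infty$, where $\nu_\pm^2=c_\pm^2-s^2$. A heteroclinic profile has $\bar v'\ne0$. A homoclinic profile may be taken even, and then $\bar v'$ has just one zero, a simple one at $0$. The linearized operator is
\[
L(v,u)=\big((u+sv)',\ (su-p'(\bar v)v-v'')'\big).
\]
Its kernel in $X$ is spanned by $\bar U'$, and $L\partial_s\bar U=-\bar U'$ in the homoclinic case.

The system $v_t=u_x$, $u_t=(v-v_{xx})_x$ generates a unitary group on $X$, and the remaining terms in the equation for $U-\bar U$ are locally Lipschitz on $X$. So \eqref{K} is locally well posed in $\bar U+X$, higher regularity persists, and solutions continue while they are bounded. The identities below follow by approximation with smooth solutions.

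\begin{lem}\label{wedge}
Let $I(t,x)$ be bounded in the wedge $at\le x\le bt$. Suppose that there, for large $t$,
\[
(\partial_t+\alpha\partial_x)I\le-{\sf k}*e(W)+f(t)
\]
for all $\alpha$ in a neighborhood of $[a,b]$, where ${\sf k}>0$ is continuous and $f\in L^1$. Then $I$ tends uniformly to a constant in the wedge, and $W$ decays there.
\end{lem}

\begin{proof}
From a given point of the wedge, all sufficiently late points can be reached along segments of admissible slope. Hence $\limsup I\le\liminf I$. The integral of ${\sf k}*e(W)$ along a half-line of slope $a$ issuing from a point of the wedge therefore tends to zero uniformly with the starting time. This gives the first limit in Definition \ref{decay}. Integration over the half-lines gives the second.
\end{proof}

The equation $q_t+q_{yyy}+6qq_y=0$ has the solitons $Q_c^0(y-ct)$, where $Q^0_c(z)=\frac c2\sech^2(\sqrt c\,z/2)$. We use the following result, \cite[Theorem 4.2]{PW} in the KdV case.

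\begin{lem}[\cite{PW}]\label{PW}
Let $0<a<1/\sqrt3$. On $L^2(e^{2az}dz)$ the operator $\partial_z(-\partial_z^2+1-6Q_1^0)$ generates a $C_0$ semigroup. Zero is an isolated eigenvalue, with generalized eigenspace spanned by $(Q^0_1)'$ and $\partial_cQ_c^0|_{c=1}$. On the complementary spectral subspace the semigroup has norm $O(e^{-\beta_0t})$ for some $\beta_0>0$.
\end{lem}

We also use standard Weyl theory and the Borg--Marchenko theorem, which says that the Weyl function determines the potential on a half-line \cite{T}. A star denotes complex conjugation, or the conjugate transpose of a vector.

\section{Decay near the phase boundary}

\subsection{Proof of Theorem \ref{spec}}

Let $0\ne(v,u)\in X$ satisfy $L(v,u)=i\tau(v,u)$. By conjugation we may assume $\tau>0$. Work on $(-\infty,x_0)$, where $x_0=\infty$ in the heteroclinic case and $x_0=0$ in the homoclinic case. Set
\[
R=|\bar v'|,\quad w=u+sv,\quad h=-Mv-sw,\quad Y=Rv'-R'v,\quad r=i\tau v/R .
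\]
Let a dot denote the derivative with respect to $\ell=\int_{-\infty}^xR$. Since $MR=0$, the eigenvalue equation gives
\[
\dot Y=h+sw,\qquad \dot w=r,\qquad \dot h=sr-i\tau w/R,\qquad \dot r=i\tau Y/R^3 .
\]
Thus $Z=(Y-s\ell w,\,w)^T$ satisfies $\dot Z=(h-s\ell r,\,r)^T$ and
\[
\ddot Z=\tau\Sigma HZ,\qquad \Sigma=\begin{pmatrix}0&-i\\ i&0\end{pmatrix},
\]
where $H$ is the real positive definite matrix of the form $Z^*HZ=|Y|^2/R^3+|w|^2/R$. Put
\[
A_0=Z^*\Sigma Z=2\Im(Y^*w),\qquad A_1=Z^*\Sigma\dot Z,\qquad A_2=\dot Z^*\Sigma\dot Z=2\Im(h^*r).
\]
Then
\begin{equation}\label{cone}
\dot A_0=2\Re A_1,\qquad \dot A_1=A_2+\tau Z^*HZ,\qquad \dot A_2=2\tau\Re(\dot Z^*HZ).
\end{equation}

At $-\infty$ the exponents $ik$ of the limiting ODE solve $k^4+\nu_-^2k^2+2s\tau k-\tau^2=0$. This convex quartic has two real roots with $k_1k_2<0$, and two roots $a\pm ib$ with $b>0$. Comparing coefficients gives
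\[
b^2=\nu_-^2+3a^2-k_1k_2,\qquad s\tau=a(a^2+b^2-k_1k_2).
\]
So $b>\nu_-$, $b>|a|$ and $sa\ge0$. By Levinson's theorem, after normalization, $w\sim e^{ikx}$ with $k=a-ib$. Also $h/w\to s-\tau/k$ and $Rr/w\to ik$. It follows that $Z,\dot Z\to0$ and
\[
\frac{RA_2}{2|w|^2}\to sa+\tau\frac{b^2-a^2}{a^2+b^2}>0 .
\]
By \eqref{cone}, $A_1$ is real, and $A_0,A_1,A_2>0$ near $-\infty$.

Suppose $A_0,A_1>0$ and $A_2\ge0$ at some point. Let $Z^c$ be the componentwise conjugate of $Z$. Then $(Z^c)^*\Sigma Z^c=-A_0$ and $Z^*\Sigma Z^c=0$, so we may write $\dot Z=\alpha Z+\alpha'Z^c$. Here $\alpha=A_1/A_0>0$ and $A_2=(\alpha^2-|\alpha'|^2)A_0$, so $|\alpha'|\le\alpha$. The strict Cauchy--Schwarz inequality gives $|(Z^c)^*HZ|<Z^*HZ$. Therefore $\dot A_2>0$. It follows that all three quantities are positive and increasing on $(-\infty,x_0)$.

In the heteroclinic case this contradicts $A_0(+\infty)=0$. In the homoclinic case $Y(0-)=|\bar v''(0)|v(0)$, so $\Im(v^*w)(0)>0$. But $(v^*,u^*)(-x)$ is an eigenfunction for the same eigenvalue, and for it this quantity has the opposite sign. \qed

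\subsection{Proof of Theorem \ref{main}(i)}

We write the proof in the homoclinic case. In the heteroclinic case set $\sigma\equiv s$, and omit all terms with $\partial_s\bar U$ and the second component of $\Pi$. For $E=(\eps,\omega)$ let
\[
\Pi^\sigma E=\big(\langle\eps,\partial_z\bar v^\sigma\rangle,\ \langle\eps,\bar u^\sigma-u_\pm\rangle+\langle\omega,\bar v^\sigma-v_\pm\rangle\big).
\]
Since $m''\ne0$, the map $\Pi^s$ is injective on the span of $\bar U'$ and $\partial_s\bar U$. The implicit function theorem gives $C^1$ functions $\sigma,\xi$ with
\[
U=\bar U^{\sigma(t)}(z)+E(t,z),\quad z=x-\xi(t),\quad \Pi^\sigma E=0,\quad \|E\|_X+|\sigma-s|\le C\delta .
\]
Put $\rho=\dot\xi-\sigma$, $h=p(\bar v^\sigma+\eps)-p(\bar v^\sigma)$ and ${\sf n}=h-p'(\bar v^\sigma)\eps$. Then
\begin{equation}\label{E}
E_t=L^\sigma E+\rho E_z-(0,{\sf n}_z)+S,\qquad S=\rho\,\partial_z\bar U^\sigma-\dot\sigma\,\partial_\sigma\bar U^\sigma .
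\end{equation}
Fix $\nu<\frac14\min\nu_\pm$. For large $A$ set
\[
\|E\|_A^2=\int\sech^2(z/A)\,e(E),\qquad [E]=\|\sech(\nu z)E\|_{L^2\times H^{-1}} .
\]
Constants $C$ do not depend on $A$. Differentiating $\Pi^\sigma E=0$ gives
\begin{equation}\label{par}
|\rho|\le C\|E\|_A,\qquad|\dot\sigma|\le C\|E\|_A^2 .
\end{equation}
The second bound is quadratic because the second component of $\Pi^\sigma$ annihilates $\partial_z\bar U^\sigma$ and the range of $L^\sigma$.

With $\phi=A\tanh(z/A)$ and ${\cal G}=\int_0^\eps h\,d\eps$, integration by parts yields
\begin{equation}\label{vir}
\begin{aligned}
\frac d{dt}\int\phi\,\eps\omega={}&-\int\phi'\Big(\frac{\omega^2}2+\dot\xi\eps\omega+\frac32\eps_z^2-\eps h+{\cal G}\Big)+\frac12\int\phi'''\eps^2\\
&-\int\phi\,\bar v^\sigma_z{\sf n}+\int\phi(S_1\omega+S_2\eps).
\end{aligned}
\end{equation}
We have ${\cal G}-\eps h=-\frac12p'(\bar v^\sigma)\eps^2+O(|\eps|^3)$, $s^2<c_\pm^2$, $|\phi|\le|z|$ and $|\phi'''|\le4A^{-2}\phi'$. Hence
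\begin{equation}\label{vir2}
\frac d{dt}\int\phi\,\eps\omega\le-C^{-1}\|E\|_A^2+C[E]^2 .
\end{equation}

\begin{lem}\label{ehr}
Let $\lambda>0$. If $A$ is large, then for all real $\tau$, complex $E\in X$ and complex $\alpha_1,\alpha_2$,
\[
[E]\le\lambda(\|E\|_A+|\alpha_1|+|\alpha_2|)+A\big(\|F\|_{H^{-3}(-A,A)}+|\Pi^sE|\big),
\]
where $F=(i\tau-L)E-\alpha_1\bar U'-\alpha_2\partial_s\bar U$.
\end{lem}

\begin{proof}
Otherwise take counterexamples with $A\to\infty$ and $[E]=1$. Along a subsequence the $\alpha_i$ converge and $E$ converges weakly on bounded sets. The limit lies in $X$ and satisfies $\Pi^sE=0$, and $[E]=1$ by Rellich's theorem. If $|\tau|\to\infty$, the equation forces the limit to vanish. So we may assume that $\tau$ converges, and then $(i\tau-L)E=\alpha_1\bar U'+\alpha_2\partial_s\bar U$.

If $\tau\ne0$, then $i\tau-L$ is invertible on the span of $\bar U',\partial_s\bar U$, and Theorem \ref{spec} puts $E$ in that span. Let $\tau=0$. In the homoclinic case, the second component of $\Pi^s$ gives $\alpha_2m''=0$, so $E-\alpha_1\partial_s\bar U\in\ker L$. In the heteroclinic case $\omega+s\eps+\alpha_1\bar v$ is constant, so $\alpha_1=0$ and $E\in\ker L$. In every case $\Pi^sE=0$ gives $E=0$, a contradiction.
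\end{proof}

Write \eqref{E} as $E_t-LE=\rho\bar U'-\dot\sigma\partial_s\bar U+F$. Then $\|F\|_{H^{-3}(-A,A)}+|\Pi^sE|\le C\delta\|E\|_A$. Multiply by a time cutoff supported in $[0,T]$ and equal to one on $[1,T-1]$. Apply Lemma \ref{ehr} to the Fourier transform in time. Plancherel's theorem gives
\[
\int_0^T[E]^2\le C(\lambda^2+A^2\delta^2)\int_0^T\|E\|_A^2+CA^2\delta^2 .
\]
Choose $\lambda$, then $A$, then $\delta$. By \eqref{vir2}, $\int_0^\infty\|E\|_A^2\,dt<\infty$. By \eqref{par}, $\sigma$ has a limit $s^*$. Since $E_t$ is bounded in $H^{-3}$, we get $E(t)\rightharpoonup0$ in $X$. The equation for $\rho$ then gives $\rho\to0$.

Finally, let $I(t,x)=\int\phi(z+\xi(t)-x)\,\eps\omega\,dz$. Identity \eqref{vir} gives $(\partial_t+\alpha\partial_x)I$, with $\alpha$ in place of $\dot\xi$. Its localized terms are $O(A\|E\|_A^2)$, hence integrable in time. Choose $\beta$ with $|s|+2\beta<\min c_\pm$, and take $A$ large and $\delta$ small accordingly. Then Lemma \ref{wedge} applies in $[s-\beta,s+\beta]$. \qed

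\section{A rigidity property of the KdV equation}

The next proposition imposes no condition as $y\to-\infty$.

\begin{prop}\label{kdv}
Let $q$ be a real distribution solution of $q_t+q_{yyy}+6qq_y=0$ on $\RR^2$. Assume that $t\mapsto q(t)\in L^2_{\rm loc}$ is weakly continuous, that $q_y\in L^2_{\rm loc}(\RR^2)$, and that
\begin{equation}\label{tail}
\cM(t,y):=\int_y^\infty q^2\le C(1+y-Kt_+)^{-2}\qquad(y\ge Kt_+).
\end{equation}

{\rm(a)} The function $q$ is smooth, $0\le q\le K/2$, and $|\partial_y^iq|\le C_iq$, with $C_i$ depending only on $i$ and $K$. In particular $q\equiv0$ or $q>0$.

{\rm(b)} We have $\Delta:=qq_{yy}-q_y^2+q^3\ge0$. If $\Delta=0<q$ at a point $(t,y)$, then $q(t,\cdot)$ is a translate of some $Q^0_c$.

{\rm(c)} If $-\partial_y^2-q(t_0)$ has spectrum below $-c/4<0$, then $c\le K$, and $\cM(t,y_0+ct)\ge(c/4)^{3/2}$ for some $y_0$ and all $t\ge t_0$.
\end{prop}

\begin{proof}
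\emph{Step 1: the Lax pair.} By \eqref{tail}, $\int_y^\infty|q|\le C(1+y-Kt_+)^{-1/2}$. For $\Im k\ge0$, $k\neq0$ and $\lambda=k^2$, let $f\sim e^{iky+4ik^3t}$ be the Jost solution at $+\infty$ of the first equation in
\begin{equation}\label{lax}
\psi_{yy}+(q+\lambda)\psi=0,\qquad\psi_t=q_y\psi-(2q-4\lambda)\psi_y .
\end{equation}
Both $f$ and $f_y$ are continuous in $(t,y,k)$.

The second equation also holds. Indeed, a spatial mollification $q^\epsilon$ solves KdV with right side $h_y$, where $h=3(q^\epsilon)^2-3(q^2)^\epsilon$. For its Jost solution, the defect $d$ in the second equation satisfies $d_{yy}+(q^\epsilon+\lambda)d=-h_yf$ and $e^{-iky}d\to0$. The Volterra equation and one integration by parts give $|e^{-iky}d|\le C\int_y^\infty|h|$. This tends to zero boundedly as $\epsilon\to0$.

Where $f\ne0$, \eqref{lax} shows that there is a function $S$ with
\begin{equation}\label{S}
S_y=f^{-2},\qquad S_t=-(2q-4\lambda)f^{-2},
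\end{equation}
and $fS$ is a second solution of \eqref{lax}. If $\Re k>0$, then $f$ has no zeros.

\emph{Step 2: the left Weyl solution.} For a solution of \eqref{lax}, $\varrho=|\psi|^2$ satisfies
\[
\varrho_t+\big(\varrho_{yy}-6|\psi_y|^2-6\Re\lambda\,\varrho\big)_y=0 .
\]
Let $\Re\lambda\ge0$ and $l\ge1$. Test with $\Phi=(1+y/l)_+^4\chi(y)$, where $\chi=1$ for $y\le0$ and $\chi=0$ for $y\ge1$. Expanding $\int_0^lx^3(a_x+a/x)^2\ge0$ gives
\[
\int_0^lxa^2\le\int_0^lx^3a_x^2+l^2a(l)^2 .
\]
Use this with $a=|\psi|$ and $x=y+l$. We obtain, locally uniformly in $t$ and uniformly in $l$,
\begin{equation}\label{speed}
\frac d{dt}\int\Phi\varrho+6\int_{y<0}\Phi'\,\frac{(\Im\psi^*\psi_y)^2}{\varrho}\le C .
\end{equation}
So square integrability at $-\infty$ propagates forward in time.

Take $\psi=f$ with $k=1$, so that $\Im f^*f_y=1$. If $f(t_0)$ were square integrable at $-\infty$, then \eqref{speed} would give $\int_{-\infty}^0\varrho\le C$ on $[t_0,t_0+1]$ and $\int_{t_0}^{t_0+1}\int_{-l/2}^0\varrho^{-1}\le Cl$. By Cauchy--Schwarz, $l^2\le Cl$ for all $l$, which is false. Thus $-\partial_y^2-q(t)$ is in the limit point case at both ends.

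Let $M_\pm(t,y,\lambda)$ be the logarithmic derivatives of the Weyl solutions at $\pm\infty$. Then $M_+=f_y/f$, and $\pm\Im M_\pm>0$ if $\Im\lambda>0$. For $0<\arg k<\pi/4$, forward propagation and uniqueness show that the left Weyl solution is $f(S+b)$ with $b$ independent of $t$. Hence $f^{-2}(M_--M_+)^{-1}-S$ does not depend on $(t,y)$.

\emph{Step 3: no reflection.} For real $k>0$ we may take $S=if^*/(2kf)$, and $M_+-M_+^*=2ik/|f|^2$. Passing to boundary values, we see that
\[
{\sf R}(k)=\frac{f^*}{f}\,\frac{M_--M_+^*}{M_--M_+}\in L^\infty(0,\infty)
\]
does not depend on $(t,y)$. For $0<k_1\le k\le k_2$, uniformly in $t\le0$,
\[
{\sf R}(k)=e^{-2iky-8ik^3t}\,\frac{M_-+ik}{M_--ik}+O(y^{-1/2}).
\]
The fraction is analytic in the first quadrant, where $|M_--ik|\ge\Re k$. Integrate over $[k_1,k_2]$, and deform the path for the main term into $0<\arg k<\pi/4$. Let $t\to-\infty$, then $y\to\infty$. We get $\int_{k_1}^{k_2}{\sf R}=0$. So ${\sf R}=0$, that is, $M_-=M_+^*$ for almost every $k>0$.

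Fix $(t,y)$, and define ${\sf r}(\vk)=-M_\pm(-\vk^2)$ for $\pm\Re\vk>0$, $\Im\vk>0$. Then $\Im{\sf r}>0$, and the two boundary values on the imaginary axis agree almost everywhere. By Morera's theorem for the bounded function $({\sf r}+i)^{-1}$, ${\sf r}$ is a Herglotz function. As $\vk\to\infty$ along a ray in $\Re\vk>0$, the Volterra equation gives
\[
{\sf r}-\vk\to0,\qquad\int_{y_1}^{y_2}({\sf r}-\vk)\,dy=-\frac1{2\vk}\Big(\int_{y_1}^{y_2}q\,dy+o(1)\Big).
\]
The first relation and the Herglotz representation imply $\Im({\sf r}-\vk)\ge0$. The second then implies $q\ge0$.

\emph{Step 4: proof of {\rm(c)}.} Put $\vk=\sqrt c/2$ and $k=i\vk$. By oscillation theory $f(t_0,\cdot)$ has a zero, which we write as $y_0+ct_0$. We claim that $f(t,\cdot)$ has a zero in $[y_0+ct,\infty)$ for all $t\ge t_0$.

If this fails at $t_1$, let $t_2<t_1$ be the last earlier time at which it holds. For $t_2<t\le t_1$ and a large fixed $Y$, \eqref{S} gives
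\[
\frac d{dt}\int_{y_0+ct}^Yf^{-2}\,dy=S_t(t,Y)+2qf^{-2}\big|_{y=y_0+ct}\ge S_t(t,Y).
\]
The integral is therefore bounded as $t\downarrow t_2$. This contradicts Fatou's lemma, because $f(t_2,\cdot)^{-2}$ is not integrable at a zero. The claim follows.

On the half-line to the right of a zero,
\[
\|f_y\|^2+\vk^2\|f\|^2=\int qf^2\le\|q\|\,\|f\|^{3/2}\|f_y\|^{1/2},
\]
so $\|q\|^2\ge\vk^3$. Now \eqref{tail} gives $c\le K$.

\emph{Step 5: moments.} The spectrum lies in $[-K/4,\infty)$. So for real $|\vk|>\sqrt K/2$, ${\sf r}$ is real and analytic, and ${\sf r}(\vk)\ne{\sf r}(-\vk)$. This gives Marchenko's representation
\[
{\sf r}=\vk+\int\frac{d\nu(\zeta)}{\zeta-\vk},\qquad\nu\ge0,\quad\operatorname{supp}\nu\subset[-\sqrt K/2,\sqrt K/2],
\]
with $\int(\vk^2-\zeta^2)^{-1}d\nu<1$ for $\vk>\sqrt K/2$. The moments of $\nu$ thus satisfy $\nu_0\le K/4$ and $|\nu_i|\le C_i\nu_0$. Expanding ${\sf r}_y={\sf r}^2+q-\vk^2$ at $\vk=\infty$ gives
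\[
q=2\nu_0,\qquad\partial_y\nu_i=2\nu_{i+1}-\sum_{a+b=i-1}\nu_a\nu_b .
\]
This and the KdV equation prove (a). It also gives $\Delta=16(\nu_0\nu_2-\nu_1^2)\ge0$. If $\Delta=0<q$, then $\nu$ is a point mass. For the potential $2a^2\sech^2(ay)$, the measure is the mass $a^2\sech^2(ay)$ at the point $-a\tanh(ay)$, and every point mass has this form. The Borg--Marchenko theorem on both half-lines proves (b).
\end{proof}

We write $c(q)=\sup_t\big(-4\inf\operatorname{spec}(-\partial_y^2-q(t))\big)\le K$. It is positive if $q\not\equiv0$. For a soliton it equals the speed.

\section{Long-wave estimates}

We now work to the left of the phase boundary. Subtract $U_-$ and multiply the variables by constants. Since $p''(v_-)\ne0$, \eqref{K} becomes
\begin{equation}\label{N}
v_t=u_x,\qquad u_t=(v-v_{xx}-g(v))_x,\qquad g(v)=3v^2+O(v^3),
\end{equation}
with $g''$ bounded. The sound speed is now one. This section and the next prove the following.

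\begin{prop}\label{res}
Let $-1<\alpha_1<\alpha_2<1$. There is $\delta>0$ with the following property. Let $U$ solve \eqref{N} for $t\ge0$, with $\sup_{t,x}\int_x^{x+1}e(U)<\infty$ and $\int_{x<\alpha_2t}e(U)\le\delta^2$ for large $t$. Then there are solitons $U_j$ with endstate $0$, speeds $\alpha_1>s_1\ge s_2\ge\cdots$, and centers $x_j(t)$, such that
\[
U-\sum_{s_j\ge a}U_j(x-x_j(t))
\]
decays in $[a,\alpha_1]$ for every $a>-1$. Moreover $\dot x_j\to s_j$, $x_j-x_{j+1}\to\infty$, and $\sum(1+s_j)^{3/2}\le C\delta^2$.
\end{prop}

Constants $C_U$ may depend on the solution, and on the scale introduced below. Constants $C$ depend on neither.

\subsection{The momentum function}

With $G'=g$ and $G(0)=0$, we have
\[
(uv)_t+J_x=0,\qquad J=-\tfrac12(u^2+v^2+3v_x^2)+\tfrac12(v^2)_{xx}+vg-G .
\]
Fix $\alpha_*<1$ larger than $|\alpha_1|$ and $\frac12$, and fix $\alpha_0$ with $-\alpha_*<\alpha_0<\min(\alpha_1,0)$. Let ${\sf k}=e^{-|x|/L_0}/(2L_0)$, so that ${\sf k}-L_0^2{\sf k}''$ is the Dirac mass. Define $I$, up to an additive constant, by
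\[
I_x=-{\sf k}*(uv),\qquad I_t={\sf k}*J .
\]
It measures the momentum to the right of $x$. For $L_0$ large, $\delta$ small and $t$ large,
\begin{equation}\label{mon}
(\partial_t+\alpha\partial_x)I\le-C^{-1}{\sf k}*e(U)+C_Ue^{-t/C}\qquad(|\alpha|\le\alpha_*,\ x\le\alpha_1t).
\end{equation}
Since $I(t,-\infty)$ is constant, the oscillation of $I$ in this region is at most $C\delta^2$. By Lemma \ref{wedge}, $U$ decays and $I$ tends to a constant in every wedge $[a,\alpha_1]$ with $a>-\alpha_*$.

For a \emph{scale} $\eta>0$ put $\theta=\eta^2/4$ and
\[
y=\eta(x+t),\qquad v=\eta^2V,\qquad u=\eta^2(V+2\theta B),\qquad A=V+\theta B .
\]
Replace $t$ by $\eta^3t/2$, $I$ by $\eta^{-3}I$ and $g(v)$ by $\eta^{-4}g(\eta^2V)$, keeping the same names. Then
\begin{equation}\label{VB}
V_t=B_y,\qquad A_t+(V_{yy}+g(V))_y=0 .
\end{equation}
Multiplying $\eta$ by $\sqrt K$ multiplies $y$, $t$ and $I$ by $K^{1/2}$, $K^{3/2}$ and $K^{-3/2}$. The small solitons are $(V,B)=(Q_c,-cQ_c)(y-ct)$, where $Q_c$ is even and
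\[
Q_c''+g(Q_c)=\mu^2Q_c,\qquad\mu=\mu(c)=\sqrt{c(1-\theta c)} .
\]
Their speed in the variables of \eqref{N} is $-1+2\theta c$.

The momentum density is $P=V^2+2\theta VB$. Let $\Phi(t,y)$ be a weight with exponentially decaying derivatives, $\Phi(t,-\infty)=0$ and $\Phi(t,+\infty)$ constant. Define
\[
\cP[\Phi]=\int(\Phi_y-4L_0^2\theta\,\Phi_{yyy})\,I\,dy .
\]
This equals $\int\Phi P$ when $\Phi(t,+\infty)=0$. In all cases
\begin{equation}\label{flux}
\frac d{dt}\cP[\Phi]=\int\Phi_tP-\Phi_y\big(\theta B^2+3V_y^2-2(Vg-G)\big)+\Phi_{yyy}V^2,
\end{equation}
and $|Vg-G|\le C|V|^3$.

\subsection{The induction}

\emph{Stage $j$} consists of a $C^1$ curve $y=\gamma_j(t)$ with $\dot\gamma_j\to c_j>0$, and a choice of the constant in $I$, such that
\begin{equation}\label{H1}
\lim_{R\to\infty}\limsup_{t\to\infty}\sup_{|y-\gamma_j(t)+R|\le1}|I(t,y)|=0 .
\end{equation}
The line $x=\alpha_0t$ gives stage $0$. For $j\ge1$ we also require $\gamma_j\le\gamma_0$, and a $C^1$ function $\tilde c_j(t)\to c_j$ such that
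\begin{equation}\label{H2}
\int^\infty\Big(|\dot{\tilde c}_j|^2+|\dot\gamma_j-\tilde c_j|^2+\int_{z<0}e^{\mu(\tilde c_j)z}\,|V(t,\gamma_j+z)-Q_{\tilde c_j}(z)|^2dz\Big)dt<\infty .
\end{equation}
These conditions do not depend on the scale.

Fix a stage. Choose $r(t)\uparrow\infty$, with $\dot r\to0$, so slowly that
\begin{equation}\label{H3}
\lim_{R\to\infty}\limsup_{t\to\infty}\sup_{\gamma_j-2r\le y\le\gamma_j-R}|I|=0 .
\end{equation}
Put $\Gamma=\gamma_j-r$. Let $\cR$ be the region $y\le\Gamma(t)$, restricted to large times. There $0<\dot\Gamma<1/(2\theta)$. We write $o(1)$ for a quantity that tends to zero as the earliest time involved tends to infinity. The solution is fixed in this limit, and the scale ranges over a compact set.

For $y\le\gamma_j(t)$ we have
\begin{equation}\label{crude}
\theta|V|\le\delta,\qquad|g''(V)-6|\le C\delta,\qquad|I|+\int_{y<\gamma_j}V^2\le C\delta^2\theta^{-3/2}.
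\end{equation}
In the same region, \eqref{mon} with $|\alpha|\le\frac12$ gives
\begin{equation}\label{order}
I(t,y)\le I(t-h,y')+o(1)\qquad\text{if}\quad\frac h{4\theta}\le y-y'\le\frac{3h}{4\theta}.
\end{equation}
Following a line of slope $1/(2\theta)$ forward to $\Gamma$ shows that $I\ge-o(1)$ in $\cR$. Integrating \eqref{mon} with $\alpha=0$ over a unit square $\Box$ of the $(t,y)$-plane gives, for $\theta\le1$,
\begin{equation}\label{box}
\iint_\Box(V^2+\theta^2B^2)\le C\sup_\Box|I|+o(1).
\end{equation}
To the right of $\Gamma$ the local energy is at most $C_U$, and $|I|\le C_U(1+y-\Gamma)$.

\subsection{Local bounds and a barrier}

\begin{lem}\label{local}
Fix a time and work in $y\le\gamma_j$. Let $\lambda>0$.

{\rm(a)} Let $S$ be an interval of length $l\in[\theta^{1/4},1]$, and $2S$ its concentric double. Let $\chi_S$ be a standard cutoff equal to one on $S$ and supported in $2S$. Put $\iota=|\int\chi_SP|$, $N=\int_SV^2$ and $D=\int_{2S}(V_y^2+\theta B^2)$. Then $\iota\le Cl^{-1}\int_{2S}|I|$, $N\le2\iota+4\theta D$, and
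\[
\int_S|V|^3\le\big(\lambda+8\theta\sup_S|V|\big)D+C_\lambda\big(\iota^{2/3}+(\iota/l)^{1/2}\big)N .
\]

{\rm(b)} Let $\varsigma=\pm(y-y_0)$, and suppose $|I|\le\Lambda$ for $0\le\varsigma\le3l$, where $l\le1$. If $\theta$ and $\delta$ are small in terms of $\lambda,\Lambda,l$, then
\[
\int_0^{2l}(\varsigma^{10}V^2+\varsigma^{12}|V|^3)\,d\varsigma\le\lambda\int_0^{3l}\varsigma^{12}(V_y^2+\theta B^2)\,d\varsigma+C_{\lambda,\Lambda}.
\]
\end{lem}

\begin{proof}
The first bound follows from $\int\chi_SP=\cP[\chi_S]$, and the second from $V^2\le2P+4\theta^2B^2$. Thus either $N\le8\theta D$ or $N\le4\iota$. In the first case the cubic bound is immediate. In the second use $\sup_S|V|\le(N/l)^{1/2}+2(ND)^{1/4}$ and Young's inequality.

For (b), sum (a) over the dyadic intervals $[l',2l']$ with $\theta^{1/4}\le l'\le l$, noting that $\theta/l'^2\le\theta^{1/2}$. The remaining interval $\varsigma\le2\theta^{1/4}$ contributes $O(1)$ by \eqref{crude}.
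\end{proof}

\begin{lem}\label{barrier}
There are constants $I_0\in(0,\frac18)$ and $C_1$ such that the following holds for small $\theta,\delta$ and large $t_0$. Let $\ell_0(t)$ be a line of slope one. Suppose that $I\le I_0$ at the points of $\cR$ with $t_0\le t\le t_1$ and $y\ge\ell_0(t)$. Then for $0\le z\le\Gamma(t_1)-\ell_0(t_1)$,
\[
I(t_1,\ell_0(t_1)+z)\le C_1e^{-z/8}+C_1\sup_yI(t_0,y)_++o(1).
\]
The supremum is over $\ell_0(t_0)+\frac z2+\frac{t_1-t_0}6-2\le y\le\Gamma(t_0)$. It is omitted if this set is empty or if $z\le10$.
\end{lem}

\begin{proof}
We may assume $z>10$. If $t_1-t_0\le4\theta$, use \eqref{order}. Otherwise put $(t_2,y_2)=(t_1-4\theta,\ \ell_0(t_1)+z-2)\in\cR$. Choose $\sigma\in\{\frac13,\frac23\}$ with $|\sigma-c_j|\ge\frac16$, and let $\ell(t)$ be the line of slope $\sigma$ through this point. Follow it backward until it meets $t=t_0$ or $\Gamma$, at a time $t_3$. Along it, $\ell-\ell_0\ge z-3+(t_1-t)/3$. Take
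\[
\Phi=\phi(y-\ell)\,\chi(y-\ell_0),\qquad\phi(\varsigma)=(1+e^{-\varsigma/4})^{-1},
\]
where $\chi$ is nondecreasing, equals $\varsigma_+^{13}$ for $\varsigma\le\frac12$, and equals one for $\varsigma\ge1$.

For $y\ge\ell_0+1$, we have $|\phi'''|\le\phi'/16$. So the quadratic terms in \eqref{flux} are at most $-\frac15\phi'(V^2+V_y^2+\theta B^2)$. If $I_0$ is small, they absorb the cubic term on $\ell_0+2\le y\le\Gamma+r/2$, by Lemma \ref{local}(a).

For $0<\varsigma=y-\ell_0<3$, we have $\Phi_y\asymp e^{-(\ell-\ell_0)/4}\varsigma^{12}$ and $|\Phi_{yyy}|\le C\varsigma^{-2}\Phi_y$. Also $-\Phi_y\le\Phi_t\le0$ and $P\ge-\theta^2B^2$. Lemma \ref{local}(b) now gives
\[
\frac d{dt}\cP[\Phi]\le Ce^{-(\ell-\ell_0)/4}+C_Ue^{-r/8}e^{-(\Gamma-\ell)/4}.
\]
Since $\ell$ is transversal to $\Gamma$, it follows that $\cP[\Phi](t_2)\le\cP[\Phi](t_3)+Ce^{-z/4}+o(1)$.

The kernel defining $\cP[\Phi]$ is comparable to $\phi'(y-\ell)$ for $y\ge\ell_0+1$, and is $O(e^{-z/4})$ on $[\ell_0,\ell_0+1]$. By \eqref{order} and $I\ge-o(1)$,
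\[
I(t_1,\ell_0(t_1)+z)\le C\cP[\Phi](t_2)+Ce^{-z/4}+o(1).
\]
If $\ell(t_3)=\Gamma(t_3)$, then $\cP[\Phi](t_3)=o(1)$ by \eqref{H3}. If $t_3=t_0$, split its integral at the midpoint of $\ell_0$ and $\ell$. The two parts give the first two terms in the stated bound.
\end{proof}

Fix $C_0$ with $C_1e^{-z/8}+(1+z)^{-2}\le C_0(1+z)^{-2}$ for $z\ge0$.

\begin{defi}
An \emph{$\epsilon$-record} at the scale $\eta$ is a point $(t_1,y_1)\in\cR$ with $y_1\ge1/\epsilon$ and $I(t_1,y_1)=I_0$, such that
\[
I(t,y)\le C_0(1+y-y_1)^{-2}+\epsilon\qquad\text{for }(t,y)\in\cR,\ t\le t_1,\ y\ge y_1 .
\]
The scale is \emph{active} if it has an $\epsilon$-record for every $\epsilon>0$.
\end{defi}

By \eqref{crude}, an active scale satisfies $\theta^{3/2}\le C\delta^2$.

\begin{lem}\label{inactive}
If no scale is active, then for each $c>0$, $I\to0$ uniformly in $ct\le y\le\Gamma(t)$.
\end{lem}

\begin{proof}
Pass to a scale so small that $c,c_j>2$ and Lemma \ref{barrier} applies. The line $\ell_0=t+Y$ enters $\cR$ at a time $t_0$ that tends to infinity with $Y$. For this $t_0$ the supremum in the lemma is omitted. If $I$ reaches $I_0$ in $\cR\cap\{y\ge\ell_0\}$, the lemma shows that the first such point is an $o(1)$-record. For large $Y$ this is excluded. Hence $I\le C_1e^{-(y-\ell_0)/8}+o(1)$ in that region. Let $t\to\infty$, then $Y\to\infty$.
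\end{proof}

\section{Emergence of the next soliton}

\begin{prop}\label{next}
Let $\delta$ be small, independently of $U$ and $j$. If some scale is active at stage $j$, there is a stage $j+1$ with the following properties.

{\rm(a)} We have $\gamma_j-\gamma_{j+1}\to\infty$ and, with the constant of stage $j$,
\[
\lim_{R\to\infty}\limsup_{t\to\infty}\sup_{\gamma_{j+1}+R\le y\le\gamma_j-R}|I|=0 .
\]

{\rm(b)} Let $W$ be $U$ minus the soliton of speed $c_{j+1}$ centered at $\gamma_{j+1}$. Then $\int_t^{t+1}\int_{|y-\gamma_{j+1}|\le R}e(W)\to0$ for every $R$.

{\rm(c)} The new $I$ is the old one minus the momentum of this soliton. In the variables of \eqref{N}, that momentum is at least $(1+s_{j+1})^{3/2}$, where $s_{j+1}$ is the speed of the soliton.
\end{prop}

Suppose the proposition fails for a sequence of solutions $U_n$ and stages, with $\delta_n\to0$. We pass to subsequences freely and often omit $n$. Choose an active scale $\eta_n$ larger than half the supremum of the active scales, and work at that scale. Then $\theta_n\to0$. Choose $\epsilon_n\le1/n$ so that the scales $2^i\eta_n$, $1\le i\le n$, have no $n\epsilon_n$-record.

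Now take a very late $\epsilon_n$-record at the scale $\eta_n$, and move it to the origin. We take it so late that, for $t\ge-n$, we have $r\ge n^2/\theta_n$ and all terms $o(1)$ are at most $\epsilon_n$. This includes terms of the form $C_Uo(1)$. We require it for all scales in $[2^{-n}\eta_n,2^n\eta_n]$ and all values $R\le n$ of the parameter in Section \ref{persist}. This is possible because $U_n$ and $\epsilon_n$ are fixed before the record is chosen.

\subsection{Compactness}

Call a sequence of points $(t_n,y_n)$ \emph{admissible}, with constant $\Lambda$, if $t_n\ge0$, $0\le y_n\le\Gamma(t_n)-r(t_n)/2$, and
\[
I(t,y)\le\Lambda(1+y-y_n)^{-2}+\Lambda\epsilon_n\qquad\text{for }(t,y)\in\cR,\ t\le t_n,\ y\ge y_n .
\]

\begin{lem}\label{compact}
Translate an admissible sequence to the origin. There are $K,C$, depending only on $\Lambda$, such that for large $n$
\begin{equation}\label{forward}
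I(t,y)\le C(1+y-Kt_+)^{-2}+C\epsilon_n\qquad\text{in }\cR\cap\{y\ge Kt_+\}.
\end{equation}
For all $T,Y,\beta>0$, large $n$ and $y\le Y$,
\begin{equation}\label{behind}
\sup_{|t|\le T}|I(t,y)|+\int_{-T}^T\int_{y-1}^y(V^2+V_y^2+\theta B^2)\le C_{\Lambda,T,Y,\beta}\,e^{\beta|y|}.
\end{equation}
Along a subsequence, $V\to q$ in $L^2_{\rm loc}$, $A\to q$ in $C_{\rm loc}(\RR;H^{-3}_{\rm loc})$, and $I\to\cM$ locally uniformly, with $q,\cM$ as in Proposition \ref{kdv}.
\end{lem}

\begin{proof}
\emph{Step 1: proof of \eqref{forward}.} Pass to the scale $\sqrt K\eta_n$, where $K$ is a large power of $4$. There $I\le\Lambda K^{-1/2}(1+y)^{-2}+\Lambda\epsilon_n$ for $t\le0\le y$. Apply Lemma \ref{barrier} with $\ell_0=t$ and $t_0=0$. As long as $I\le I_0$ in $\cR\cap\{y\ge t\}$, it gives
\[
I\le C_0(1+y-t)^{-2}+C\epsilon_n
\]
in that region. A first point with $I=I_0$ would be a $C\epsilon_n$-record, and there is none. So the bound holds for all $t\ge0$.

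\emph{Step 2: a bound in $L^2$.} Enlarge $T$, and take $Y>KT+5$. By \eqref{forward} and \eqref{box}, $V$ is bounded in $L^2([-T,T]\times[Y,Y+1])$. Equation \eqref{VB} implies
\[
\theta V_{tt}+V_{ty}+(V_{yy}+g(V))_{yy}=0 .
\]
Test with $\tau(t)^4e^{\beta y}\chi(y)$. Here $\tau$ is a cutoff in $(-T,T)$, and $\chi$ falls from one to zero on $[Y,Y+1]$. Since $g(V)\ge2V^2$,
\[
\iint\tau^4e^{\beta y}\chi V^2\le C+C\iint\tau^2e^{\beta y}\chi|V| .
\]
By Cauchy--Schwarz, $f(t)=1+\int_{y<Y}e^{\beta y}V^2$ is bounded in $L^1_{\rm loc}(-T,T)$.

\emph{Step 3: proof of \eqref{behind}.} Let $\Phi=e^{3\beta y}$ for $y\le Y-4$, with $\Phi'>0$ for $y<Y$ and $\Phi'=(Y-y)_+^{12}$ for $y\ge Y-3$. Since $I\ge-1$, for a suitable $C$ we have
\[
Z:=\cP[\Phi]+C\asymp1+\int\Phi'|I| .
\]
Put $D=\int\Phi'(V_y^2+\theta B^2)$. On a unit interval at $y\le Y-2$ we have $\iota\le CZe^{-3\beta y}$. Thus \eqref{flux} and Lemma \ref{local} give
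\[
\dot Z+\tfrac12D\le CZ^{2/3}f .
\]
Cutting $\Phi$ off near $Y-4$, where $I$ is bounded, shows that $Z\le Cf+C\theta D$. Also $Z^{2/3}\le C/\theta$ by \eqref{crude}. Hence $Z^{5/3}\le CZ^{2/3}f+CD$, and $w=Z^{1/3}$ satisfies
\[
\dot w+C^{-1}w^3\le Cf .
\]
Therefore $w(t)\le C(t-t')^{-1/2}+C\int_{t'}^tf$ for $t'<t$, whatever the value of $w(t')$. So $Z$ and $\int D\,dt$ are bounded on compact subsets of $(-T,T)$. With \eqref{order}, this proves \eqref{behind} with $3\beta$ in place of $\beta$.

\emph{Step 4: convergence.} Locally, $V$ is bounded in $L^2_tH^1_y$, $A-V\to0$ in $L^2$, and $A_t$ is bounded in $L^1_tH^{-3}_y$. The Aubin--Lions--Simon lemma makes $A$ precompact in $L^2_tH_y^{-3}$. By interpolation $V\to q$ in $L^2_{\rm loc}$ along a subsequence. Then $g(V)\to3q^2$ and $P\to q^2$ in $L^1_{\rm loc}$. So $q$ solves KdV, and \eqref{VB} gives the convergence of $A$. By \eqref{forward}, $I\to\cM$ in distributions. By \eqref{behind}, $\cM$ is locally bounded. Thus Proposition \ref{kdv} applies, and $\cM$ is continuous.

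Let $\Phi'$ be a multiple of $(l^2-(y-y_0)^2)_+^{12}$ with integral one. By \eqref{flux} and Lemma \ref{local}(b), $\cP[\Phi]-C_lt$ is nonincreasing on bounded time intervals. Its limit is continuous, so it converges locally uniformly. By \eqref{order}, $I(t,y)$ lies, up to a vanishing error, between two such averages centered within $O(l)$ of $y$, at times $t\pm O(\theta)$. Let $n\to\infty$, then $l\to0$.
\end{proof}

\subsection{The fastest soliton}

The original records are admissible. Their limit $q_0$ has $\cM(0,0)=I_0$, so $c(q_0)>0$. Put $c_\flat=c(q_0)/2$ and $I_1=I_0c_\flat^{3/2}$.

Call a point $(t_1,y_1)$ \emph{leading} if $t_1\ge0$, $c_\flat t_1\le y_1\le\Gamma(t_1)-r(t_1)/2$, and
\[
I\le I_1\qquad\text{in }\cR\cap\{0\le t\le t_1,\ y\ge y_1-c_\flat(t_1-t)\}.
\]
Apply Lemma \ref{barrier} at the scale $\sqrt{c_\flat}\,\eta_n$, using the record property at $t=0$. It shows that all sequences of leading points are admissible with one constant $\Lambda$. Let $c^*$ be the supremum of $c(q)$ over the limits of such sequences, along all subsequences. It is finite by Lemma \ref{compact}. The points $(0,Y)$ are leading for a large fixed $Y$, so $c^*\ge2c_\flat$.

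\begin{lem}\label{fast}
Some sequence of leading points has as its limit a KdV soliton of speed $c^*$.
\end{lem}

\begin{proof}
Let $c_\flat<c<c^*$. Take leading points $(t_n,y_n)$ whose limit satisfies $c(q)>c$. By Proposition \ref{kdv}(c), the equation $\cM(t,Y(t))=I_1/2$ defines a curve for $t$ larger than some $T$, and $Y(t)-ct\to\infty$. The conservation laws for $q^2$ and $q$ give, at $y=Y(t)$,
\[
\dot Y=\frac{2qq_{yy}-q_y^2+4q^3}{q^2},\qquad\frac d{dt}\int_{Y(t)}^\infty q\,dy=-\frac\Delta q\le0 .
\]
So $|\dot Y|\le C$, and $\Delta/q$ is integrable along the curve.

Choose a large $\tau$ at which $Y(t)-ct$ is at least as large as at all earlier times. Then $(t_n+\tau,y_n+Y(\tau))$ is leading for large $n$. Indeed, the line $y=Y(\tau)-c_\flat(\tau-t)$ lies to the right of $Y$ on $[T,\tau]$, and there we use the convergence of $I$ and \eqref{forward}. For $0\le t\le T$ it lies far to the right of the origin, and \eqref{forward} suffices. For $t\le0$ it lies to the right of the line belonging to $(t_n,y_n)$. The new point is not within $r$ of $\Gamma$, because $I$ tends to $I_1/2$ there.

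Let $c\uparrow c^*$, with $\tau$ and then $n$ growing fast enough. We get a diagonal sequence of leading points. Its limit $\tilde q$ is also the $C^\infty_{\rm loc}$ limit of the translates of the $q$'s. The translated curves converge to a curve $\tilde Y$ through the origin, with $\tilde Y(t)\le c^*t$ for $t\le0$. Along it $\tilde\cM=I_1/2$ and $\tilde\Delta=0$. By Proposition \ref{kdv}(b), $\tilde q(t)$ is a soliton profile for every $t$. Since $\tilde q$ solves KdV, it is a traveling soliton. Its speed is at least $c^*$ by the bound on $\tilde Y$, and at most $c^*$ by definition.
\end{proof}

\subsection{Proof of Proposition \ref{next}}\label{persist}

Let $(t_n,y_n)$ be given by Lemma \ref{fast}. After a fixed change of scale, $c^*=1$ and $c_\flat\le\frac12$. We show that this soliton persists for all time.

For $c$ near one, $Q_c\to Q^0_c$ smoothly as $\theta\to0$. The profile ODE gives, uniformly, $|\partial_z^iQ_c|\le C_ie^{-\mu|z|}$, $|\partial_z^i\partial_cQ_c|\le C_i(1+|z|)e^{-\mu|z|}$, and $Q_c'\ge C^{-1}e^{\mu z}$ for $z\le-1$.

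\emph{Step 1: modulation.} Fix an odd $\zeta\in C_c^\infty$ with $\int\zeta(Q_1^0)'\ne0$. Define the position $\gamma(t)$ of the soliton by $\int\zeta(z)A(t,\gamma+z)\,dz=0$, and write $z=y-\gamma$. Let $\omega>0$ be small. Continue $\gamma$ from $t_n$ to the first time $T_n\le\infty$ at which equality holds in one of
\begin{gather}
\sup_{-1/\omega\le z\le\Gamma-\gamma}\Big|I-\int_z^\infty(Q_1^0)^2\Big|+\|A-Q^0_1\|_{H^{-3}(|z|<1/\omega)}\le\omega,\label{B1}\\
\sup_{t-1\le t'\le t}|\gamma(t)-\gamma(t')-(t-t')|\le1/100 .\label{B2}
\end{gather}
By Lemma \ref{compact}, $T_n-t_n\to\infty$. On $[t_n,T_n]$ we have $\gamma\le\Gamma-r$, by \eqref{H3}. By \eqref{B1} and \eqref{B2}, the points $(t,\gamma(t)+C)$ are leading for a fixed $C$. So \eqref{behind} holds uniformly around them. Together with \eqref{box} and \eqref{VB}, it bounds $A(t)$ in $H^{-3}(z-1,z+1)$ by $Ce^{|z|/20}$ inside $\cR$.

Let $\vartheta$ denote any bound that tends to zero when $n\to\infty$ and then $\omega\to0$. Write $Q=Q_{c(t)}(z)$ and
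\[
V=Q+\eps,\qquad B=-cQ+b,\qquad a=\eps+\theta b,\qquad P_\eps=\eps^2+2\theta\eps b .
\]
Thus $P=(1-2\theta c)Q^2+2Q(a-\theta c\eps)+P_\eps$. By the implicit function theorem we may choose $c(t)=1+O(\vartheta)$ so that $\int Q(a-\theta c\eps)=0$. The preceding bounds give, at each time,
\begin{equation}\label{weak}
\Big|\int\chi a\Big|+\theta\int|\chi\eps|+\Big|\int\chi P_\eps\Big|\le\vartheta
\end{equation}
whenever $\chi$ and its derivatives are $O(e^{-|z|/2})$.

Put $\rho=\dot\gamma-c$, $h=g(Q+\eps)-g(Q)$ and ${\sf n}=h-g'(Q)\eps$. Then $|{\sf n}|\le C\eps^2$ everywhere, and ${\sf n}\ge2\eps^2$ for $z<0$. The equations are
\begin{equation}\label{eb}
\begin{aligned}
\eps_t-\dot\gamma\eps_z-b_z&=S_1:=\rho Q'-\dot c\,\partial_cQ,\\
a_t-\dot\gamma a_z+(\eps_{zz}+h)_z&=S_2:=(1-\theta c)S_1+\theta\dot c\,Q .
\end{aligned}
\end{equation}
Let $\nu=11/10$, and let $R$ be large. Define $\phi(z)=\Psi(\mu z)$, where $\mu=\mu(c(t))$, $\Psi(-\infty)=0$ and $\Psi'(x)=(e^{-\nu x}+e^{x-R})^{-1}$. Put
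\[
\cE=\int\phi'(\eps^2+\eps_z^2+\theta b^2),\qquad\cN=\int_{z<0}e^{\mu z}\eps^2,\qquad d=\gamma_j-\gamma\ge r .
\]
The bounds $\vartheta$ and $C_U$ may depend on $R$, but the constants $C$ do not. Direct inspection gives
\begin{equation}\label{wt}
\frac{(1+\phi^2)e^{-2\mu|z|}}{\phi'}\le Ce^{-0.9\mu|z|},\qquad\frac{\phi\,e^{-\mu|z|}}{\phi'}\le C\big(e^{-\mu|z|}+e^{-R/3}\big).
\end{equation}

Differentiating $\int\zeta a=0$ gives $|\rho|\le C(\cE^{1/2}+\cE)$. Differentiating the other orthogonality condition, and using $Q'''+g'(Q)Q'=\mu^2Q'$, gives
\[
\Big(\int Q\,\partial_cQ+O(\vartheta)\Big)\dot c=\int Q'{\sf n}-\rho\int Q'(a-\theta c\eps).
\]
The coefficient of $\dot c$ is close to $\frac12$. The last integral is bounded both by $\vartheta$ and by $C\cE^{1/2}$. Since $Q'>0$ behind the soliton,
\begin{equation}\label{push}
C^{-1}\cN-C\cE\le\dot c\le C(\cN+\cE).
\end{equation}

\emph{Step 2: a virial inequality.} Let $\cV=\cP[\phi(\cdot-\gamma)]-\int\phi\,(P-P_\eps)$, which plays the role of $\int\phi P_\eps$. With ${\cal G}=\int_0^\eps h\,d\eps$, equations \eqref{flux} and \eqref{eb} give
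\begin{align*}
\dot\cV={}&-\int\phi'(\theta b^2+3\eps_z^2+cP_\eps)+\int\phi'''\eps^2+2\int\phi'(\eps h-{\cal G})-2\int\phi\,Q'{\sf n}\\
&+2\int\phi\big(S_1a+(S_2-S_1)\eps\big)+\int\Big(\frac{\dot\mu}\mu z-\rho\Big)\phi'P_\eps .
\end{align*}
Write $\phi'=e^{2\sigma}$ and $w=e^\sigma\eps$. Then
\[
\int\phi'(3\eps_z^2+c\eps^2)-\phi'''\eps^2=\int3w_z^2+(c-\sigma'^2+\sigma'')w^2 .
\]
Here $\sigma'^2\le\nu^2\mu^2/4$, $\sigma''\ge-(1+\nu)^2\mu^2/8$ and $c\ge\mu^2$. So the last coefficient is at least $0.14\mu^2$, and the first two terms of $\dot\cV$ sum to at most $-C^{-1}\cE$.

Next, $|\eps h-{\cal G}|\le C(Q\eps^2+|\eps|^3)$. The last two bounds of Lemma \ref{local}(a) apply to $(\eps,b)$, with $P_\eps$ in place of $P$. By \eqref{B1}, \eqref{behind} and \eqref{H3}, unit intervals have $\iota\le\vartheta e^{|z|/10}$ for $z\le0$, and $\iota\le\vartheta$ for $0\le z\le d-C_U$. Because $\frac23\cdot\frac1{10}<(\nu-1)\mu$, we obtain
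\[
\int\phi'|\eps|^3\le\vartheta(\cE+\cN)+C_Ue^{-\mu d}.
\]

The last term of $\dot\cV$ is at most $\vartheta(\cE+\cN)$, by \eqref{weak} and $|\int\phi'P_\eps|\le C\cE$. By \eqref{weak} again, the term with $S_1,S_2$ is at most
\[
\vartheta(\cE+\cN)+C\cE^{1/2}\int\phi\,e^{-\mu|z|}(|\eps|+\theta|b|).
\]
By \eqref{wt}, the tails of this integral, of $\int\phi'Q\eps^2$ and of $\int\phi Q'{\sf n}$ can be absorbed. Thus there is $R_0$, independent of large $R$, such that
\begin{equation}\label{V}
\dot\cV\le-C^{-1}\cE+C{\cal L}+\vartheta\cN+C_Ue^{-\mu d},\qquad{\cal L}:=\int_{|z|\le R_0}\eps^2 .
\end{equation}

\emph{Step 3: the local term.} Take $\beta_0$ from Lemma \ref{PW} for the exponent $\nu/2<1/\sqrt3$. We claim that for each $\lambda>0$ there is a large $R$ such that, for small $\omega$ and large $n$,
\begin{equation}\label{lin}
\int_{t-1}^t{\cal L}\le\lambda\int_{t-R}^te^{-\beta_0(t-t')}(\cE+\cN)(t')\,dt'\qquad(t_n+R\le t\le T_n).
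\end{equation}

Otherwise take counterexamples with $R\to\infty$ and $\vartheta\to0$, and translate $t$ to $0$. Let $\varsigma^2=\int_{-1}^0{\cal L}$. Then $\varsigma\to0$ by Lemma \ref{local}(a), \eqref{weak} and \eqref{behind}. Divide \eqref{eb} by $\varsigma$. Locally in $t\le0$, the function $\eps/\varsigma$ is bounded in $L^2_tH^1_z$, and $\theta b/\varsigma\to0$ in $L^2$. The terms ${\sf n}/\varsigma$ and $\dot c/\varsigma$ tend to zero in $L^1$. The function $\rho/\varsigma$ is bounded in $L^2$ up to an error tending to zero in $L^1$. By \eqref{weak}, $\rho a_z/\varsigma\to0$.

As in Lemma \ref{compact}, a subsequence of $\eps/\varsigma$ converges in $L^2_{\rm loc}$. Its limit $\psi$ is nonzero and satisfies
\[
\psi_t+(\psi_{zz}-\psi+6Q_1^0\psi)_z=\varrho(t)(Q_1^0)',\qquad\int\zeta\psi=\int Q^0_1\psi=0,
\]
for some $\varrho\in L^2_{\rm loc}$, together with $\int_{-\infty}^0e^{\beta_0t}\int e^{\nu z}\psi^2<\infty$. Since $C_c^\infty$ is a core for the adjoint generator, $\psi$ is given by Duhamel's formula. By Lemma \ref{PW}, its component in the complementary subspace either vanishes or grows at least like $e^{\beta_0|t|}$ as $t\to-\infty$. The integral bound excludes growth. The orthogonality conditions then give $\psi=0$. This contradiction proves \eqref{lin}.

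\emph{Step 4: the preceding soliton.} We claim that for finite $T\le T_n$,
\begin{equation}\label{int}
\int_{t_n}^Te^{-\mu d}\le o(1)\Big(1+\int_{t_n}^T(\cE+\cN)\Big).
\end{equation}
If $|c_j-1|>\frac1{10}$, this follows from \eqref{B2} and $d\ge r$, since $d$ then varies at a linear rate. This covers $j=0$.

Otherwise $j\ge1$. By \eqref{B1}, the momentum near $\gamma$ is bounded below. Since $P=V(V+2\theta B)$, it follows that $\int_{|z|\le1}V^2\ge1/C_U$. So \eqref{H2} gives $\int_{t_n}^Te^{-\mu(\tilde c_j)d}=o(1)$. To change the exponent, put
\[
F(d,c,c')=\int_d^\infty\frac{e^{-\mu(c)x}-e^{-\mu(c')x}}{c'-c}\,dx .
\]
This function is smooth, and $|F|+|\nabla F|\le Ce^{-0.9d}$ in the relevant range. Evaluating at $c'=\tilde c_j(t)$, we get
\[
e^{-\mu d}\le e^{-\mu(\tilde c_j)d}-\dot F+Ce^{-0.9d}\big(|\rho|+|\dot c|+|\dot\gamma_j-\tilde c_j|+|\dot{\tilde c}_j|\big).
\]
Use $e^{-0.9d}x\le e^{-0.3d}x^2+e^{-1.5d}$, the bounds on $\rho$ and $\dot c$, and \eqref{H2}. The term $e^{-1.5d}$ is absorbed on the left, and \eqref{int} follows.

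\emph{Step 5: there is no exit.} Fix $\lambda$ small, then $R$, then $\omega$. By Lemma \ref{fast}, as $n\to\infty$,
\[
c(t_n)\to1,\qquad\cV(t_n)\to0,\qquad\int_{t_n}^{t_n+R}{\cal L}\to0 .
\]
Integrate \eqref{push} and \eqref{V}, sum \eqref{lin} over unit intervals, and use \eqref{int}. For finite $T\in[t_n+R,T_n]$ we obtain
\begin{equation}\label{key}
\int_{t_n}^T(\cE+\cN)\le C(c(T)-1)_++C(-\cV(T))_++\epsilon_n',\qquad\epsilon_n'\to0 .
\end{equation}

Suppose $T_n<\infty$ along a subsequence. Let $q$ be a limit centered at $(T_n,\gamma(T_n))$, and let $c(T_n)\to\hat c$. Then $c(q)\le c^*=1$, and
\[
\int Q^0_{\hat c}\,(q(0)-Q_{\hat c}^0)=0,\qquad\cV(T_n)\to\int\phi\,(q(0)-Q^0_{\hat c})^2\ge0 .
\]
The ground state of $-\partial_z^2-Q^0_{\hat c}$ is $(Q_{\hat c}^0)^{1/2}$, with eigenvalue $-\hat c/4$. By the orthogonality relation, its Rayleigh quotient for $-\partial_z^2-q(0)$ is also $-\hat c/4$. Hence $\hat c\le c(q)\le1$.

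So the right side of \eqref{key} tends to zero at $T=T_n$. It follows that $c\to1$ uniformly, that $\rho\to0$ in $L^1$ on unit intervals, and that $q=Q_1^0(y-t)$ for $t\le0$. By Lemma \ref{compact}, including the tail bound \eqref{forward}, the left sides of \eqref{B1} and \eqref{B2} tend to zero at $T_n$. This contradicts the definition of $T_n$.

\emph{Step 6: conclusion.} Fix a large $n$, so that $T_n=\infty$. Since $c$ and $\cV$ are bounded, \eqref{key} gives $\int^\infty(\cE+\cN)<\infty$. Also $\cE+\cN\le C_U$. Set $\gamma_{j+1}=\gamma$ and $\tilde c_{j+1}=c$. Then $c$ has a limit $c_{j+1}$, and \eqref{H2} and (b) hold. By \eqref{eb}, $(\eps,b)$ is uniformly continuous in time with values in $H^{-3}_{\rm loc}$. So it tends weakly to zero on bounded sets, and $\rho\to0$.

Apply Lemma \ref{barrier} to the lines of slope $c_\flat$ through $(t_1,\gamma(t_1)+C)$, starting at any late time $t_0$. For large $t_1$ the set in the supremum is empty. Letting $t_1$ and then $t_0$ tend to infinity, and using \eqref{H3}, we obtain (a).

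Hence $I(t,\gamma(t)+z)$ converges locally uniformly to the momentum function of the soliton, normalized to vanish at $+\infty$. Subtracting its limit at $-\infty$ gives \eqref{H1} at stage $j+1$. In the variables of \eqref{N} this limit is close to $\frac23\eta^3$, while $1+s_{j+1}$ is close to $\eta^2/2$, in both cases with small relative error. This gives (c). So the proposition holds for $U_n$, contrary to the choice of $U_n$. \qed

\subsection{Proof of the main results}

\begin{proof}[Proof of Proposition \ref{res}]
Apply Proposition \ref{next} as long as there is an active scale. The oscillation of $I$ is at most $C\delta^2$, so (c) gives $\sum(1+s_j)^{3/2}\le C\delta^2$. If the process does not stop, then $s_j\to-1$. If it stops, Lemma \ref{inactive} applies.

In either case, fix $a>-1$ and $\epsilon>0$. For large $R$ and late times, the region $at\le x\le\alpha_0t$ is covered by $R$-neighborhoods of finitely many curves $\gamma_j$ and finitely many gaps. In each gap the oscillation of $I$ is at most $\epsilon$. Near the curves, the remainder decays by (b), or, for $\gamma_0$, by Lemma \ref{wedge}.

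A line $x=\text{const}$ meets a gap in a time interval. By \eqref{mon} with $\alpha=0$, the integral of ${\sf k}*e(U)$ over this interval is at most $C\epsilon+o(1)$. Integrating also in $x$, we see that the gaps contribute at most $C_a\epsilon$ to both limits in Definition \ref{decay}. The tails of the solitons in the gaps are small when $R$ is large. Let $\epsilon\to0$. The wedge $[\alpha_0,\alpha_1]$ was treated after \eqref{mon}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}{\rm(ii)}]
We have $\|E\|_X\le C\delta$ and $|\dot\xi-s|\le C\delta$. So for large $t$, $U-U_-$ has norm $O(\delta)$ in $x<(s-\beta/2)t$. Proposition \ref{res} applies with $\alpha_1=(s-\beta)/c_-$ and $\alpha_2=(s-\beta/2)/c_-$. The symmetry $(x,u)\to(-x,-u)$ treats the right phase. Part (i) covers the wedge between them.
\end{proof}

\begin{proof}[Proof of Corollary \ref{stab}]
By the orbital stability theorems of \cite{BDDJ}, data sufficiently close to $\bar U$ satisfy \eqref{close} as long as the solution exists. The solution is then global by Section \ref{prelim}.
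\end{proof}

\section{Remarks on the remaining cases}

Theorem \ref{main} does not describe the radiation outside the subsonic cone. Inside the cone, the remainder in $v$ tends to zero uniformly, but the full energy norm is shown to decay only in the time average of Definition \ref{decay}.

The condition $p''(v_\pm)\ne0$ is what makes KdV the long-wave limit. At an inflection point of $p$ the limit can be the focusing modified KdV equation, which has breathers, and our argument does not apply. We have not treated the borderline case $m''=0$, variable capillarity, or viscosity.

\end{document}
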